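\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Submodular methods in Kakeya problems for curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a planar set which meets each of a $t$-dimensional family of graphs of polynomials of degree at most $d$ in dimension $s$ has dimension at least
$s+\min\{1,\min_{1\le k\le d+1}(\frac tk+\frac{(k-1)s}2)\}$,
provided the family has equal Hausdorff and packing dimension. This is sharp for all $d$, $s$ and $t$. The lower bound also holds for circles and for all cinematic families. We prove the corresponding theorem for projections onto the osculating spaces of a nondegenerate curve in $\R^n$, when either the set or the set of directions has equal Hausdorff and packing dimension. The proofs use submodularity to reduce to the theorem of Ren and Wang for lines.
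\end{abstract}

\maketitle

\section{Introduction}

The Furstenberg set problem asks how small a set can be if it meets each of a $t$-dimensional family of curves in dimension at least $s$. When $s=1$ this is a Kakeya problem. Guth and Katz \cite{GK} settled two discrete models of the Kakeya problem, in which the incidences are exact. We shall work with a problem about dimension, where the curves have thickness and all scales must be controlled at once.

For lines in the plane the answer is $\min\{s+t,\frac{3s+t}2,s+1\}$. This was proved by Orponen and Shmerkin \cite{OS} for families with equal Hausdorff and packing dimension, and then by Ren and Wang \cite{RW} in general. We consider curves with any number of parameters. We say that $\mathcal F\subset C^{d+1}([0,1])$ is {\it cinematic of order $d$} if there is a constant $C$ so that
\begin{equation}\label{cine}
\|f-g\|_{C^{d+1}}\le C\sum_{j=0}^d|f^{(j)}(x)-g^{(j)}(x)|
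\end{equation}
for all $f,g\in\mathcal F$ and $x\in[0,1]$. Such a family is bi-Lipschitz to a subset of $\R^{d+1}$. Examples are the polynomials of degree at most $d$ and, with $d=2$, suitably localized arcs of circles.

Given $0<s\le1$ and $0<t\le d+1$, we choose $c$ so that the numbers
\begin{equation}\label{weights}
\lambda_j^*=\min\{1,\max\{0,c-js\}\},\qquad 0\le j\le d,
\end{equation}
add up to $t$, and we let $u_m=\lambda^*_0+\dots+\lambda^*_{m-1}$. In particular
$$u_1=\min\Big\{1,\ \min_{1\le k\le d+1}\Big(\frac tk+\frac{(k-1)s}{2}\Big)\Big\}.$$
We fix $1\le m\le d$ and write $J_f(x)=(x,f(x),\dots,f^{(m-1)}(x))$. The planar problem is the case $m=1$. Hausdorff and packing dimension are denoted by $\dim_H$ and $\dim_P$.

\begin{theorem}\label{furst}
Let $\mathcal F$ be cinematic of order $d$ with $\dim_H\mathcal F=t$. For each $f\in\mathcal F$ let $X_f\subset[0,1]$ have $\dim_HX_f\ge s$. Suppose that either
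$$\text{\rm(a)}\quad\dim_P\mathcal F=t,\qquad\text{or}\qquad\text{\rm(b)}\quad\dim_P\bigcup_fX_f=s.$$
Then any set $K\subset\R^{m+1}$ containing $J_f(x)$ for all $f\in\mathcal F$ and $x\in X_f$ has $\dim_HK\ge s+u_m$.
\end{theorem}

For circles the bound is
$$\min\Big\{s+t,\ \frac{3s+t}2,\ 2s+\frac t3,\ s+1\Big\}.$$
Wolff \cite{W} showed that a set containing a circle of every radius has dimension $2$. The bound $s+\min\{s,t\}$, which is sharp when $t\le s$ or $s=1$, is due to F\"assler, Liu and Orponen \cite{FLO} for circles and to Zahl \cite{Z} for families of higher order. Further estimates for circles are in \cite{GHORT}, and curves with two parameters are treated in \cite{OPY}. We know of no earlier result giving the exponents above for general $s<t$ when $d\ge2$. Notice that (b) is automatic when $s=1$. Thus the curves $J_f([0,1])$ always fill out a set of dimension at least $1+\min\{t,m\}$.

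Our second theorem concerns the restricted projection problem of F\"assler and Orponen \cite{FO}. Let $n=d+1$ and let $\gamma:[0,1]\to\R^n$ be a $C^n$ curve for which $\det(\gamma,\gamma',\dots,\gamma^{(n-1)})$ never vanishes. Let $\pi_x$ be the orthogonal projection onto the span of $\gamma(x),\dots,\gamma^{(m-1)}(x)$.

\begin{theorem}\label{proj}
Let $A\subset\R^n$ be a Borel set with $\dim_HA=t$ and let $\Theta\subset[0,1]$ have $\dim_H\Theta=s$. Suppose that either {\rm(a)} $\dim_PA=t$, or {\rm(b)} $\dim_P\Theta=s$. Then
$$\sup_{x\in\Theta}\dim_H\pi_x(A)\ge u_m.$$
\end{theorem}

For instance, if $m=1$ and $\dim_HA=\dim_PA=t$, then for $v\le\min\{t,1\}$ we get
$$\dim_H\{x:\dim_H\pi_x(A)<v\}\le\max\Big\{0,\ \max_{2\le k\le n}\frac{2(kv-t)}{k(k-1)}\Big\}.$$
For arbitrary $A$, the left side was known to be at most $v$ by \cite{PYZ} and \cite{Z}. Gan, Guo and Wang \cite{GGW} used decoupling to prove that $\dim_H\pi_x(A)=\min\{t,m\}$ for almost every $x$. The case $s=1$ of Theorem \ref{proj} gives another proof of that statement.

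Under hypothesis (a), both theorems are sharp for polynomials, for all $d$, $m$, $s$ and $t$. Under (b) we can show sharpness only for the discretized form, Theorem \ref{disc}. We expect that the theorems hold with neither (a) nor (b), as they do for lines, but we have not been able to prove this.

Here is how the proofs go. We count the curves while resolving each of $x,f,f',\dots,f^{(d)}$ at its own scale. The exponent of this count is a submodular Lipschitz function of the exponents of the scales. Where one gap between consecutive scales is larger than the others, one derivative of $f$ moves along a line while the rest stand still, and the theorem of Ren and Wang applies. The difficulty is that the curves look curved exactly where several gaps are tied. In case (a) we zoom in until the counting function is affine, so that the ties do not matter. In case (b) we prove a minimum principle. We take an extremal counterexample and use submodularity to push one of its minima off the tied locus.

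Limiting counting functions of several scales, and their submodularity, appear in the work of Cohen, Pohoata and Zakharov \cite{CPZ}. The idea of combining projection theorems on anisotropic boxes by submodularity is used by B\'enard and He \cite{BH}. The first step in case (a) is a form of the local entropy averages of \cite{HS} and of the induction on scales in \cite{OS}. The induction on the degree in case (b) resembles the proof of decoupling for the moment curve in \cite{GLYZ}. The only deep result we use is the theorem of \cite{RW}, which is stated in the next section.

\section{Geometric Preliminaries}

In this section we describe the boxes adapted to a cinematic family, and we record what we need about lines. We fix a cinematic family which is bounded in $C^{d+1}$. We write $A\lesssim B$ when $A\le CB$ with $C$ independent of the small parameter $\delta$. The point $x=1$ may be discarded, so we work in $[0,1)$.

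Let
$$\Sigma_d=\{z\in\R^{d+1}:1\ge z_0\ge z_1\ge\dots\ge z_d\ge0\}.$$
The {\it gaps} of $z$ are $\gap_i(z)=z_{i-1}-z_i$ for $1\le i\le d$. By convention $\gap_{d+1}(z)=0$. We let $e_0,\dots,e_d$ be the standard basis, $\one_j=e_0+\dots+e_{j-1}$, and $\one=\one_{d+1}$. A {\it scale} is a pair $(L;z)$ with $z\in\Sigma_d$ and $\max_i\gap_i(z)\le L\le1$. Scales are ordered coordinatewise. The maximum $a\vee b$ of two scales is a scale, but the minimum $a\wedge b$ need not be.

A scale partitions the pairs $(f,x)$ into {\it cells}. The cell of $(f,x)$ is determined by the dyadic interval $I$ of length $\delta^L$ containing $x$, together with the dyadic intervals of length $\delta^{z_j}$ containing $f^{(j)}(x_I)$ for $0\le j\le d$. Here $x_I$ is the left endpoint of $I$, and lengths are rounded down to powers of two.

\begin{lemma}\label{taylor}
Let $(L;z)$ be a scale and let $\phi$ be the difference of two members of the family. If $|\phi^{(j)}(x)|\lesssim\delta^{z_j}$ for $0\le j\le d$, then the same holds at every $x'$ with $|x-x'|\lesssim\delta^L$.
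\end{lemma}

\begin{proof}
By \eqref{cine} we have $\|\phi\|_{C^{d+1}}\lesssim\delta^{z_d}$. Taylor's theorem gives
$|\phi^{(j)}(x')|\lesssim\sum_{i=j}^d\delta^{z_i+(i-j)L}\lesssim\delta^{z_j}$.
\end{proof}

\begin{corollary}\label{nest}
Let $a\le b$ be scales. A $b$-cell meets $O(1)$ $a$-cells. An $a$-cell meets $O(\delta^{-\|b-a\|_1})$ $b$-cells, and their union is covered by $O(1)$ $a$-cells. For any two scales $a$ and $b$, the intersection of an $a$-cell and a $b$-cell meets $O(1)$ cells of scale $a\vee b$.
\end{corollary}

\begin{proof}
By Lemma \ref{taylor}, the derivatives of two curves in one cell may be compared at any point of the interval of that cell. We compare them at the left endpoints of the intervals of the other scale and count.
\end{proof}

A {\it $(\delta,s,C)$-set} is a nonempty finite $\delta$-separated set $P$ with at most $Cr^s|P|$ points in each ball of radius $r\in[\delta,1]$. We shall use the following remark freely. Suppose a probability measure on a bounded set gives each such ball mass at most $Cr^s$, and gives each $\delta$-ball mass at most $1/M$. By pigeonholing the masses of the $\delta$-cubes, its support contains a $(\delta,s,O(C\log\frac1\delta))$-set with $\gtrsim M/\log\frac1\delta$ points.

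We identify the line $y=A+Bx$ with the point $(A,B)$, and we consider only lines with $|A|,|B|\lesssim1$. The following is Theorem 4.1 of \cite{RW}, after point-line duality, in the range that we need.

\begin{theorem}[Ren--Wang]\label{rw}
Let $0<\sigma\le1$, $\sigma\le q\le2-\sigma$ and $\eps>0$. There is $\eta>0$ so that the following holds for small $\Delta$. Suppose we are given a $(\Delta,q,\Delta^{-\eta})$-set of lines and, for each line, a $(\Delta,\sigma,\Delta^{-\eta})$-set of at least $M$ values $x\in[0,1]$. Then the corresponding points $(x,A+Bx)$ meet at least $M\Delta^{-(q+\sigma)/2+\eps}$ squares of side $\Delta$.
\end{theorem}

We shall need to allow a large constant in the hypothesis on the lines.

\begin{corollary}\label{rwD}
Suppose instead that the lines form the finite support of a probability measure $\nu$ with $\nu(B_r)\le Dr^q$ for all balls of radius $r\in[\Delta,1]$, where $D\ge1$. Then, with a smaller $\eta$, the points meet at least $D^{-1}M\Delta^{-(q+\sigma)/2+\eps}$ squares.
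\end{corollary}

\begin{proof}
We translate $\nu$ by $\lceil D\rceil$ independent uniform vectors $v_j\in[0,1]^2$. For a fixed dyadic square $S$ of side $r$, the variables $\nu(S-v_j)/(Dr^q)$ lie in $[0,1]$ and their sum has mean $\lesssim r^{2-q}\le1$. By Chernoff's inequality we may choose the $v_j$ so that the sum is $\lesssim\log\frac1\Delta$ for all $S$ with $r\ge\Delta$. The average of the translates then has a $(\Delta,q,O(\log^2\frac1\Delta))$-set in its support, and we apply Theorem \ref{rw} to this set with $\eps/2$. Translating the lines shears the plane, so each translate contributes at most a constant times the original number of squares.
\end{proof}

\section{Analytic preliminaries}

Both of our theorems will follow from a statement at a single small $\delta$.

\begin{theorem}\label{disc}
For every $\eps>0$ there is $\eta>0$ so that the following holds for small $\delta$. Let $F$ be a $(\delta,t,\delta^{-\eta})$-set in our cinematic family. For each $f\in F$ let $X_f$ be a $(\delta,s,\delta^{-\eta})$-set with at least $M$ points. Suppose that either

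{\rm(a)} for all $r\in[\delta,1]$, the set $F$ is covered by $\delta^{-\eta}r^{-t}$ balls of radius $r$, or

{\rm(b)} for all $r\in[\delta,1]$, the set $\bigcup_fX_f$ is covered by $\delta^{-\eta}r^{-s}$ intervals of length $r$.

\noindent Then the points $J_f(x)$ with $f\in F$ and $x\in X_f$ meet at least $M\delta^{-u_m+\eps}$ cubes of side $\delta$.
\end{theorem}

We argue by contradiction. We suppose that for some $\eps$ there is a sequence of counterexamples with $\eta,\delta\to0$, all satisfying (a) or all satisfying (b). In this section we turn the sequence into one function. By dyadic pigeonholing, and by increasing $M$, we may assume that $M\le|X_f|<2M$ for all $f$. We let $\Omega$ be the set of pairs $(f,x)$ with $x\in X_f$. Clearly $|\Omega|\le\delta^{-O(1)}$.

\begin{lemma}\label{uniform}
Given $N$ partitions of a finite set $\Omega$, let $\beta=(1+\log_2|\Omega|)^{-N}$. There is a subset with at least $\beta|\Omega|/2$ elements on which, for each partition, the nonempty parts have the same size up to a factor $4N/\beta$.
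\end{lemma}

\begin{proof}
By pigeonholing we find numbers $M_i$ and at least $\beta|\Omega|$ elements whose part in the $i$th partition has size in $[M_i,2M_i)$ for every $i$. They lie in at most $|\Omega|/M_i$ parts of that partition. We repeatedly delete any part in which fewer than $\beta M_i/(2N)$ of them remain. At most $\beta|\Omega|/2$ elements are lost.
\end{proof}

We enumerate the rational scales and apply Lemma \ref{uniform} to the first $N$ of them, letting $N\to\infty$ so slowly that all losses are $\delta^{o(1)}$. We replace $\Omega$ by the resulting subset. Passing to a subsequence, we find numbers $H(a)$ so that $\Omega$ meets $\delta^{-H(a)+o(1)}$ cells of each rational scale $a$, and each of these contains $\delta^{H(a)+o(1)}|\Omega|$ pairs. By Corollary \ref{nest}, $H$ extends to all scales as a nondecreasing function which is $1$-Lipschitz in the $\ell^1$ norm, with $H(0;0)=0$.

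\begin{lemma}\label{submod}
If $a$, $b$ and $a\wedge b$ are scales, then
$$H(a\vee b)+H(a\wedge b)\le H(a)+H(b).$$
\end{lemma}

\begin{proof}
By continuity we may take $a$ and $b$ rational. The $a$-cell of a random element of $\Omega$ has entropy $(H(a)+o(1))\log\frac1\delta$. By Corollary \ref{nest}, each of the $a$-cell and the $b$-cell determines the $(a\wedge b)$-cell up to $O(1)$ choices. So their mutual information is at least $(H(a\wedge b)-o(1))\log\frac1\delta$. Together they determine the $(a\vee b)$-cell up to $O(1)$ choices.
\end{proof}

We shall mostly use this in the following form. The increment of $H$ caused by raising some coordinates can only become smaller when the remaining coordinates are raised.

A cell of scale $(0;\theta\one)$ contains at most $\delta^{t\theta-o(1)}|\Omega|$ pairs. A cell of scale $(L;\one)$ involves $O(1)$ curves, so it contains at most $\delta^{sL-o(1)}M$ pairs, and $O(1)$ pairs if $L=1$. There are at most $|F|$ cells of scale $(0;\one)$. Therefore
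\begin{equation}\label{frost}
H(0;\theta\one)\ge t\theta,\qquad H(L;\one)-H(0;\one)\ge sL,
\end{equation}
and $M\le\delta^{-H(1;\one)+H(0;\one)-o(1)}$. In case (a) we have $H(0;\theta\one)=t\theta$, and in case (b) we have $H(L;0)\le sL$. The pairs for which $J_f(x)$ lies in a given $\delta$-cube meet $O(1)$ cells of scale $(1;\one_m)$. Since we began with counterexamples,
\begin{equation}\label{bad}
H(1;\one_m)<H(1;\one)-H(0;\one)+u_m.
\end{equation}

Next we say what the theorem for lines tells us about $H$.

\begin{proposition}\label{planar}
Let $1\le i\le d$, $\rho>0$ and $0<\sigma\le1$. Suppose that $w$ and $w+\rho e_{i-1}$ lie in $\Sigma_d$, that $L=\gap_i(w)$ is a largest gap of $w$, and that $\gap_{i+1}(w)\le L-\rho$. Write $w^h=w+h(e_{i-1}+e_i)$ and
$$b(h)=H(L+h;w^\rho)-H(L;w^\rho),$$
and suppose that $b(h)\ge\sigma h$ for $0\le h\le\rho$. Then whenever $\alpha\le1$, $\beta\ge0$ and $\alpha-\beta\le\sigma$, we have
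$$H(L+\rho;w+\rho e_{i-1})\ge b(\rho)+\min_{0\le h\le\rho}\big[H(L;w^h)+\alpha(\rho-h)-\beta h\big].$$
\end{proposition}

\begin{proof}
The hypotheses ensure that all the arguments of $H$ are scales. The claim gets stronger as $\alpha$ increases and $\beta$ decreases, so we may assume $0\le\beta\le1-\sigma$ and $\alpha=\beta+\sigma$. Let $q=\alpha+\beta$, so that $\sigma\le q\le2-\sigma$ and $(q+\sigma)/2=\alpha$. We may take $w$, $\rho$ and $h$ rational. Indeed, a close rational approximation changes the exponents below by an arbitrarily small amount, and the hypotheses of Corollary \ref{rwD} tolerate a factor $\Delta^{-\eta}$.

We fix a nonempty cell $Q\subset\Omega$ of scale $(L;w)$, with interval $I$, and one curve $f_0$ occurring in it. For $(f,x)\in Q$ we put $\phi=f-f_0$, $X=(x-x_I)/|I|$ and
$$\ell_f(X)=\delta^{-w_{i-1}}\big(\phi^{(i-1)}(x_I)+|I|X\phi^{(i)}(x_I)\big).$$
This is a line with bounded coefficients. Let $\Delta=\delta^\rho$. By Lemma \ref{taylor}, or by \eqref{cine} if $i=d$, we have
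\begin{equation}\label{flat}
|\ell_f(X)-\delta^{-w_{i-1}}\phi^{(i-1)}(x)|\lesssim\delta^{L-\gap_{i+1}(w)}\le\Delta.
\end{equation}

Let $\nu$ be the distribution of $\ell_f$ for a random pair in $Q$. A ball of lines of radius $\delta^h$ corresponds to $O(1)$ cells of scale $(L;w^h)$. So $\nu$ satisfies the hypothesis of Corollary \ref{rwD} with $D=\delta^{-\kappa-o(1)}$, where
$$\kappa=\max_{0\le h\le\rho}\big[qh-H(L;w^h)+H(L;w)\big].$$

Given $(f,x)\in Q$, let $Q'\subset Q$ be its cell of scale $(L;w^\rho)$. All the lines coming from $Q'$ are within $O(\Delta)$ of $\ell_f$. The part of $Q'$ over an interval of length $\delta^{L+h}$ meets $O(1)$ cells of scale $(L+h;w^\rho)$, so it has at most $\delta^{b(h)-o(1)}|Q'|$ elements. Hence the values of $X$ occurring in $Q'$ include a $(\Delta,\sigma,\delta^{-o(1)})$-set with at least $\delta^{-b(\rho)+o(1)}$ points. We attach this set to $\ell_f$. By Corollary \ref{rwD}, the points $(X,\ell_f(X))$ with $(f,x)\in Q$ meet at least
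$$\delta^{\kappa-b(\rho)-\alpha\rho+o(1)}$$
squares of side $\Delta$.

On the other hand, by \eqref{flat} each cell of scale $a=(L+\rho;w+\rho e_{i-1})$ accounts for $O(1)$ of these squares. By Corollary \ref{nest} and the uniformity of the cells, at most $\delta^{H(L;w)-H(a)-o(1)}$ such cells meet $Q$. We compare the two counts and note that $\alpha\rho-qh=\alpha(\rho-h)-\beta h$.
\end{proof}

We say that a vector $\lambda=(\lambda_0,\dots,\lambda_k)$ is {\it strict} if
$$\lambda_{i-1}<1,\qquad\lambda_i>0,\qquad\lambda_{i-1}-\lambda_i<s\qquad\text{for }1\le i\le k.$$
By averaging the vector \eqref{weights} with a small positive multiple of $\one$, we see that it is a limit of strict vectors whose sums are less than $t$. So to contradict \eqref{bad}, it is enough to prove that
\begin{equation}\label{goal}
H(1;\one_m)\ge H(1;\one)-H(0;\one)+\lambda\cdot\one_m
\end{equation}
for every strict $\lambda\in\R^{d+1}$ with $\lambda\cdot\one<t$.

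\section{Regular Families of Curves}

In this section we prove \eqref{goal} in case (a). We fix $0<\eps<s$ so small that $\lambda\cdot\one\le t-\eps$ and so that, for each $i$, the numbers
$$\alpha=\lambda_{i-1}+\eps,\qquad\beta=\lambda_i-\eps,\qquad\sigma=s-\eps$$
are allowed in Proposition \ref{planar}. Let $\ell$ be a power of two with $\sqrt\ell$ much smaller than $\eps^2$.

For an interval $J=[\theta,\theta']\subset[0,1]$ of length at most $\ell$ and for $1\le j\le d+1$, we define
$$Y_j(J)=H(\ell;\theta\one+|J|\one_j)-H(\ell;\theta\one).$$
We have $0\le Y_j(J)\le j|J|$. If $J$ is cut at a point $\theta''$ into $J_1$ and $J_2$, then Lemma \ref{submod}, applied to the vectors $\theta\one+|J|\one_j$ and $\theta''\one$, gives
\begin{equation}\label{super}
Y_j(J)\ge Y_j(J_1)+Y_j(J_2).
\end{equation}

We first reduce to short intervals. The analog of \eqref{super} holds for $H(1;\cdot)$, with no restriction on the length. Also, the function $B(z)=H(1;z)-H(\ell;z)$ is nonincreasing in $z$. Summing over the dyadic intervals $J=[\theta,\theta+\ell]$, we get
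\begin{align*}
H(1;\one_m)-H(1;0)&\ge\sum_J\big[Y_m(J)+B(\theta\one+\ell\one_m)-B(\theta\one)\big]\\
&\ge\sum_JY_m(J)+B(\one)-B(0).
\end{align*}
Since $H(\ell;0)\ge H(\ell;\one)-H(0;\one)$, this implies
\begin{equation}\label{local}
H(1;\one_m)\ge H(1;\one)-H(0;\one)+\sum_JY_m(J).
\end{equation}

By \eqref{super}, the ratios $Y_j(J)/|J|$ over the dyadic intervals containing $\theta$ form a bounded supermartingale. They converge almost everywhere to a function $y_j(\theta)$, and $Y_j(J)\ge\int_Jy_j$ for dyadic $J$. By \eqref{super} and continuity, this inequality holds for every $J$ of length at most $\ell$.

The function $\psi(\theta)=H(\ell;\theta\one)-H(0;\theta\one)$ is Lipschitz and nonincreasing, with values in $[0,\ell]$. So $|\psi'|\le\sqrt\ell$ outside a set of measure at most $\sqrt\ell$. By hypothesis (a), we have $y_{d+1}=t+\psi'$ almost everywhere. We claim that
\begin{equation}\label{claim}
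y_m(\theta)\ge\lambda\cdot\one_m\quad\text{for almost every $\theta$ with }|\psi'(\theta)|\le\sqrt\ell.
\end{equation}
Given the claim, we obtain \eqref{goal} by letting $\ell\to0$ in \eqref{local}.

We fix such a $\theta$, which we may take to be a point of convergence and a Lebesgue point for every $y_j$. Let $J_0=[\theta_-,\theta_+]$ be a dyadic interval containing $\theta$, whose length $R$ tends to zero. Uniformly for intervals $J\subset J_0$, we have
\begin{equation}\label{linearY}
Y_j(J)=y_j(\theta)|J|+o(R).
\end{equation}
The lower bound holds because $\theta$ is a Lebesgue point. The upper bound follows from \eqref{super}, the lower bound for the two complementary intervals, and the convergence of $Y_j(J_0)/R$.

Now let $z\in\Sigma_d$ have all its coordinates in $J_0$, and put $z_{d+1}=\theta_-$. We pass from $\theta_-\one$ to $z$ by adding $(z_{j-1}-z_j)\one_j$ for $j=d+1,d,\dots,1$ in turn. In the step with index $j$, the first $j$ coordinates rise from $z_j$ to $z_{j-1}$ while the others lie in $[\theta_-,z_j]$. By Lemma \ref{submod}, the increment of $H(\ell;\cdot)$ in this step lies between
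$$Y_j([z_j,z_{j-1}])\qquad\text{and}\qquad Y_j([\theta_-,z_{j-1}])-Y_j([\theta_-,z_j]).$$
We set $y_0=0$ and $g_j=y_{j+1}(\theta)-y_j(\theta)$. Then \eqref{linearY} gives
$$H(\ell;z)=\text{const}+g\cdot z+o(R).$$

Next we let the first coordinate vary. If $(L;z)$ is a scale with $L\le R$, then $H(\ell;z)-H(L;z)$ lies between its values at $\theta_+\one$ and at $\theta_-\one$. By Lemma \ref{submod} these values differ by at most $\psi(\theta_-)-\psi(\theta_+)$, which is $\lesssim\sqrt\ell R$. So for small $R$,
\begin{equation}\label{affine}
H(L;z)=\text{const}+A(L)+g\cdot z+O(\sqrt\ell R),
\end{equation}
where $A(L)=H(L;\theta_+\one)-H(0;\theta_+\one)$. By \eqref{frost} and Lemma \ref{submod}, we have $sL\le A(L)\le L$.

Let $\rho=\eps R/4$, and let $L$ minimize $A(L)-\sigma L$ on $[\rho,R]$. This function is at most $\eps R/4$ at $\rho$ and at least $\eps R/2$ on $[R/2,R]$. Hence $L<R/2$. Given $1\le i\le d$, we apply Proposition \ref{planar} with
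$$w=\theta_-\one+L\one_i+\rho\one_{i-1}.$$
The conditions on the gaps hold because $\rho\le L$. Since $w^\rho\le\theta_+\one$, we have $b(h)\ge A(L+h)-A(L)\ge\sigma h$. Inserting \eqref{affine} in the conclusion, we find that
$$\min_{0\le h\le\rho}\big[(\alpha-g_{i-1})(\rho-h)+(g_i-\beta)h\big]\lesssim\sqrt\ell R.$$
If we had $g_{i-1}<\lambda_{i-1}$ and $g_i\ge\lambda_i$, the left side would be at least $\eps\rho=\eps^2R/4$, which is impossible.

Thus in the sequence $g_j-\lambda_j$ the nonnegative terms precede the negative ones. The sum of the sequence is at least $t-\sqrt\ell-\lambda\cdot\one>0$. Therefore all its partial sums are nonnegative, and $y_m(\theta)=g\cdot\one_m\ge\lambda\cdot\one_m$. This proves \eqref{claim}.

\section{Regular Sets of Directions}

In this section we prove \eqref{goal} in case (b). By \eqref{frost} and Lemma \ref{submod},
$$sL\le H(L;\one)-H(0;\one)\le H(L;0)\le sL.$$
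The increments of $H(L;z)$ in $L$ lie between those at $z=\one$ and those at $z=0$. So
$$H(L;z)=sL+E(z)$$
for a function $E$ on $\Sigma_d$. We know that $E(\theta\one)\ge t\theta$, and we must show that $E(\one_m)\ge\lambda\cdot\one_m$.

We let $\mathcal E_k$ be the set of functions $E$ on $\Sigma_k$ which vanish at $0$, are $1$-Lipschitz in $\ell^1$, are submodular, and satisfy
\begin{equation}\label{F}
E(w+\rho e_{i-1})\ge\min_{0\le h\le\rho}\big[E(w^h)+\alpha(\rho-h)-\beta h\big].
\end{equation}
Here \eqref{F} is required whenever $\alpha\le1$, $\beta\ge0$, $\alpha-\beta\le s$, both $w$ and $w+\rho e_{i-1}$ lie in $\Sigma_k$, the $i$th gap of $w$ is a largest gap, and $\gap_{i+1}(w)\le\gap_i(w)-\rho$. By Proposition \ref{planar}, our function belongs to $\mathcal E_d$. By the Arzel\`a--Ascoli theorem, $\mathcal E_k$ is compact.

Given $E$ and $\lambda$, we write $G(z)=E(z)-\lambda\cdot z$. Let $v^*=(1,\frac{k-1}k,\dots,\frac1k,0)$. This is a point where all the gaps are tied.

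\begin{proposition}\label{tie}
If $E\in\mathcal E_k$ and $\lambda$ is strict, then
$G(v^*)\ge\min_{0\le\theta\le1}G(\theta\one)$.
\end{proposition}

Before the proof, we explain how this inequality is localized. Let $E\in\mathcal E_N$ and $z\in\Sigma_N$. Suppose that the gaps of $z$ with indices $p+1,\dots,p+k$ equal $L>0$ and that all its other gaps are smaller. We call $z_p,\dots,z_{p+k}$ the {\it steep block} of $z$, and we call $k$ its length. Let $0<\tau\le L$ be such that the other gaps, if any, are at most $L-(k+1)\tau$. A {\it $\tau$-flattening} of $z$ is a vector obtained by replacing the steep block by an arithmetic progression with gap $L-\tau$ contained in $[z_{p+k},z_p]$.

Let $z^0$ be the flattening which keeps $z_{p+k}$ fixed. For $v\in\Sigma_k$, placed in the coordinates $p,\dots,p+k$, we set
\begin{equation}\label{zoom}
E'(v)=\frac{E(z^0+k\tau v)-E(z^0)}{k\tau}.
\end{equation}
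The vector $z^0+k\tau v$ lies in $\Sigma_N$. Its gaps in the block are $L-\tau+k\tau\gap_j(v)$, and its other gaps are at most $L-\tau$. So each instance of \eqref{F} for $E'$ is an instance of \eqref{F} for $E$. (When $i=k$, we use that the convention $\gap_{k+1}=0$ forces $\rho\le\gap_k(w)$.) Thus $E'\in\mathcal E_k$. The point $v^*$ corresponds to $z$, and the points $\theta\one$ correspond to the $\tau$-flattenings of $z$.

We say that $z$ is {\it unimodal} if its sequence of gaps is first nondecreasing and then nonincreasing. The unimodal vectors form a compact set. Each of them is a multiple of $\one$ or has a steep block. A flattening can only increase the two gaps next to the block, and it leaves them at most $L-\tau$. So it preserves unimodality.

\begin{lemma}\label{descent}
Suppose Proposition \ref{tie} holds for $k$. Let $E\in\mathcal E_N$ and let $\lambda\in\R^{N+1}$ be strict. There is $c>0$, depending only on $\lambda$ and $s$, so that any $z$ with a steep block of length $k$ has, for all small $\tau$, a $\tau$-flattening $z'$ with $G(z')\le G(z)-c\tau$.
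\end{lemma}

\begin{proof}
For small $c$ the vector $(\lambda_p+c,\lambda_{p+1},\dots,\lambda_{p+k-1},\lambda_{p+k}-c)$ is strict. We apply Proposition \ref{tie} to this vector and the function \eqref{zoom}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tie}]
We use induction on $k$. Let $k=1$ and let $z$ have gap $2\rho$. We apply \eqref{F} with $w=z-\rho e_0$ and $(\alpha,\beta)=(\lambda_0,\lambda_1)$. It gives a point $z'$ with gap $\rho$ and $G(z')\le G(z)$. We iterate and pass to the limit.

Now let $k\ge2$. Suppose that for some strict $\lambda$ the minimum over $\mathcal E_k$ of
$$G(v^*)-\min_\theta G(\theta\one)$$
is $-\kappa<0$. We replace $\lambda$ by $\lambda-\kappa(e_0-e_k)$. This vector is still strict, and the displayed quantity increases by exactly $\kappa$. So for the new $\lambda$, the inequality of the proposition holds throughout $\mathcal E_k$, with equality for some $E$. We fix this $E$, and we add a constant to $G$ so that
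$$G(v^*)=\min_\theta G(\theta\one)=0.$$

Call $z\in\Sigma_k$ a {\it progression} if all its gaps are equal. For a progression with gap $L$, every $0<\tau\le L$ is allowed in \eqref{zoom}. Since the inequality holds for $E'$, we learn that
\begin{equation}\label{down}
\text{every progression $z$ has a $\tau$-flattening $z'$ with $G(z')\le G(z)$.}
\end{equation}
Taking $\tau=L$, we see that $G\ge0$ on progressions. Any other unimodal vector has a steep block of length less than $k$. By the inductive hypothesis and Lemma \ref{descent}, it does not minimize $G$ among unimodal vectors. Therefore
\begin{equation}\label{pos}
\text{$G\ge0$ on unimodal vectors, with equality only at progressions.}
\end{equation}

Suppose that $z$ is a progression with $G(z)=0$ and $0<z_k\le z_0<1$. The vectors $z\vee v^*$ and $z\wedge v^*$ have monotone gaps, so they are unimodal. The first is not a progression: the progression with the same endpoints $1$ and $z_k$ is strictly above both $z$ and $v^*$ at every interior index, and there is an interior index since $k\ge2$. By \eqref{pos} and submodularity,
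$$0<G(z\vee v^*)+G(z\wedge v^*)\le G(z)+G(v^*)=0,$$
which is absurd. So every progression at which $G$ vanishes has $z_k=0$ or $z_0=1$.

By \eqref{down}, $G$ vanishes at a progression with gap $\frac1{2k}$. Its range must be $[0,\frac12]$ or $[\frac12,1]$. Applying \eqref{down} to this progression, we find that $G(z(L))=0$ for all $0\le L\le\frac1{2k}$, where respectively
$$z(L)=L(k,k-1,\dots,0)\qquad\text{or}\qquad z(L)=\one-L(0,1,\dots,k).$$

Let $T>0$ be small. In the first case we put $e=e_k$, and in the second we put $e=-e_0$. We define
$$D(w)=G(w+Te)-G(w),$$
so that $|D|\lesssim T$. Let $T<L<\frac1{2k}$. The vector $z(L)+Te$ has a steep block of length $k-1$. By Lemma \ref{descent}, for all small $\tau$ it has a $\tau$-flattening $w+Te$ with
$$G(w+Te)\le G(z(L)+Te)-c\tau=D(z(L))-c\tau.$$
The vector $w$ lies in $\Sigma_k$ and has $k-1$ consecutive equal gaps. So it is unimodal, and $G(w)\ge0$ by \eqref{pos}. Thus $D(w)\le D(z(L))-c\tau$.

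Each coordinate of $w$ is within $k\tau$ of the same coordinate of $z(L)$. In the first case this gives $w\le z(L+k\tau)$, and the two vectors have the same last coordinate. In the second case it gives $w\ge z(L+k\tau)$, and they have the same first coordinate. In both cases submodularity gives $D(z(L+k\tau))\le D(w)$. We conclude that
$$D(z(L+k\tau))\le D(z(L))-c\tau.$$
So the Lipschitz function $D(z(L))$ has derivative at most $-c/k$ almost everywhere on $(T,\frac1{2k})$. But it is $O(T)$, and $c$ does not depend on $T$. For small $T$ this is a contradiction.
\end{proof}

We return to our function $E\in\mathcal E_d$. Lemma \ref{descent} now applies to steep blocks of every length. So the minimum of $G$ over unimodal vectors is attained at some $\theta\one$, where $G(\theta\one)\ge(t-\lambda\cdot\one)\theta\ge0$. Since $\one_m$ is unimodal, we have $G(\one_m)\ge0$. This is \eqref{goal}, and the proof of Theorem \ref{disc} is complete.

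\section{The Furstenberg and Projection Problems}

In this section we deduce Theorems \ref{furst} and \ref{proj}. We write $\mathcal H^a_\infty$ for Hausdorff content. We use the discrete Frostman lemma \cite[Proposition A.1]{FO}, whose proof works in any dimension: a bounded set with $\mathcal H^a_\infty\ge\kappa$ contains a $(\delta,a,O(1/\kappa))$-set. Given $\eps$, we take $\eta<\eps$ from Theorem \ref{disc}, and we put $\eta'=\eta/3$.

\begin{proof}[Proof of Theorem \ref{furst}]
Suppose that $\dim_HK<s+u_m-2\eps$. The family $\mathcal F$ is a countable union of bounded pieces. After dividing by a constant, each piece lies in the unit ball of $C^{d+1}$ and satisfies \eqref{cine} with the same $C$. The proof of Theorem \ref{disc} uses only these two bounds, so one $\eta$ serves for all the pieces.

A set of packing dimension $a$ is a countable union of sets of upper box dimension at most $a+\eta'$. So by countable subadditivity we may shrink $\mathcal F$ and the sets $X_f$ to arrange the following. The family is bounded and $\mathcal H^{t-\eta'}_\infty(\mathcal F)>0$. The contents $\mathcal H_\infty^{s-\eta'}(X_f)$ are bounded away from zero. In case (a) the family has upper box dimension at most $t+\eta'$, and in case (b) the set $\bigcup_f X_f$ has upper box dimension at most $s+\eta'$.

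We cover $K$ by arbitrarily small dyadic cubes, using at most $2^{j(s+u_m-2\eps)}$ cubes of side $2^{-j}$. For each $f$ there is a $j$ so that those $x\in X_f$ for which $J_f(x)$ lies in a cube of side $2^{-j}$ have content $\gtrsim j^{-2}$. For some $j$, the curves to which this $j$ is assigned have content $\gtrsim j^{-2}$. With $\delta=2^{-j}$, the discrete Frostman lemma gives sets satisfying the hypotheses of Theorem \ref{disc}, with $M\ge\delta^{-s+\eta}$. So we used $\gtrsim\delta^{-s-u_m+\eta+\eps}$ cubes of side $\delta$, which is too many.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
The functions $f_a=a\cdot\gamma$ are cinematic of order $d$. The vector $(f_a(x),\dots,f_a^{(m-1)}(x))$ is the image of $\pi_x(a)$ under a linear isomorphism, and we use it in place of $\pi_x(a)$. Suppose that $\dim_H\pi_x(A)<u_m-2\eps$ for all $x\in\Theta$. As above, we pass to a bounded Borel piece of $A$ carrying a probability measure $\mu$ with $\mu(B_r)\lesssim r^{t-\eta'}$, and to a piece of $\Theta$ with $\mathcal H^{s-\eta'}_\infty>0$, so that the appropriate box dimension is controlled.

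For each $x$ we find a large $j$ and a set $A_x\subset A$ with $\mu(A_x)\gtrsim j^{-2}$ whose projection is covered by $2^{j(u_m-2\eps)}$ cubes of side $2^{-j}$. For some $j$, the corresponding $x$ have content $\gtrsim j^{-2}$. We put $\delta=2^{-j}$ and choose a $(\delta,s-\eta',O(j^2))$-set $X$ of such $x$. The points $a$ which lie in $A_x$ for $\gtrsim j^{-2}|X|$ elements of $X$ have measure $\gtrsim j^{-2}$. We choose a $(\delta,t-\eta',O(j^2))$-set of them and let $X_{f_a}=\{x\in X:a\in A_x\}$. By Theorem \ref{disc}, the points $J_{f_a}(x)$ meet $\gtrsim j^{-2}|X|\delta^{-u_m+\eps}$ cubes of side $\delta$. By construction they meet $\lesssim|X|\delta^{-u_m+2\eps}$ cubes. This is a contradiction.
\end{proof}

\section{An Example}

In this section we show that the exponents cannot be improved for polynomials, that is, for $\gamma(x)=(1,x,\dots,x^d)$. The construction is a version with many scales of the familiar lattice example for lines.

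Let $T_0=2$, $P_N=T_{N-1}^2$, $R_N=P_N^2$ and $T_N=R_N^2$. Braces will denote the fractional part. We define sets of positive integers as follows. An integer $l\in(T_{N-1},T_N]$ belongs to $S$ if $\{l/P_N\}<s$. An integer $l\in(R_N,R_{N+1}]$ belongs to $S_j$ if $\{l/P_N\}<\lambda_j^*$. Then $S$ has lower density $s$, attained along $T_N$, and $S_j$ has density $\lambda_j^*$.

Let $X$ be the set of numbers in $[0,1]$ with a binary expansion supported in $S$. Define $A_j$ from $S_j$ in the same way, and let $A=A_0\times\dots\times A_d$. Then $\dim_HX=s$ and $\dim_HA=\dim_PA=t$. We take the curves $f_a(x)=\sum a_jx^j$ with $a\in A$, and we take $X_f=\Theta=X$.

Let $N$ be large, and write $P=P_N$, $T=T_N$ and $\delta=2^{-T}$. We truncate all expansions after $T$ digits. We fix $x\in X$ and the first $R_N$ digits of each $a_j$. There are $\delta^{-o(1)}$ choices for the latter. We claim that $f_a^{(i)}(x)$ then lies in one of $\delta^{-\lambda_i^*-o(1)}$ intervals of length $\delta$.

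This is clear if $\lambda_i^*=1$. Otherwise $\lambda_j^*+(j-i)s=\lambda_i^*$ for every $j\ge i$ with $\lambda_j^*>0$. Every nonzero digit of $x$ has a position $l$ with $\{l/P\}<s$, since $T_{N-1}<sP$. Multiplying out, we see that the part of $f_a^{(i)}(x)$ which has not been fixed equals $\sum_ln_l2^{-l}$. Here the $n_l$ are integers of size $O(T^d)$, and $l$ runs through the blocks $[kP,kP+\lambda_i^*P]$. The contribution of one block takes $O(T^d2^{\lambda_i^*P})$ values. The blocks with $kP\ge T$ contribute $O(T^d\delta)$ altogether. There are $T/P$ other blocks and $\log T=o(P)$, so the claim follows.

Thus $\dim_H\pi_x(A)\le u_m$ for every $x\in X$. Since $X$ is covered by $\delta^{-s-o(1)}$ intervals of length $\delta$, the set of all the points $J_{f_a}(x)$ has dimension at most $s+u_m$. So Theorems \ref{furst} and \ref{proj} are sharp under (a). The truncated sets satisfy both (a) and (b) of Theorem \ref{disc} with $\eta=o(1)$, so that theorem is sharp in both cases.

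\end{document}
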